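\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}
\usepackage[a4paper,total={14.5cm,23cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\trdeg}{trdeg}

\title[The Mukai--Shokurov inequality]{The Mukai--Shokurov inequality\\ and products of projective spaces}
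\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce the \emph{Mukai--Shokurov complexity} of a log canonical pair $(X,\Delta)$. It subtracts three terms from $\dim X+\rho(X)$: the coefficients of $\Delta$, the coefficients of nef Cartier summands of $-(K_X+\Delta)$, and $\rho(X)$ times the pseudo-index of what remains. We prove that it is non-negative on every variety of Fano type. Thus Shokurov's complexity bound, the bound on nef complexity, and the generalized Mukai inequality are special cases of one inequality. We also prove a gap theorem: if the pair is $\epsilon$-log canonical and the invariant is smaller than both $\epsilon$ and the pseudo-index, then $X$ is a product of projective spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties are defined over $\CC$ and have positive dimension, unless we say otherwise.

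The number $\dim X+\rho(X)$ bounds the size of the anticanonical class of a variety $X$ in three different senses.

The first counts effective divisors. If $X$ is $\QQ$-factorial, $(X,\Delta)$ is log canonical and $-(K_X+\Delta)$ is nef, then the coefficients of $\Delta$ add up to at most $\dim X+\rho(X)$. The difference is Shokurov's \emph{complexity}. Brown, McKernan, Svaldi, and Zong \cite{BMSZ} proved this bound and showed that complexity less than one forces $X$ to be toric.

The second counts nef Cartier divisors. If $X$ is a klt Fano variety and $-K_X\equiv\sum m_jM_j$ with $m_j>0$ and $M_j\not\equiv0$ nef and Cartier, then $\sum m_j\le\dim X+\rho(X)$. Equality occurs only on products of projective spaces. This was conjectured by Gongyo \cite{Gon} and proved by Enwright, Filipazzi, Gongyo, Moraga, Svaldi, Wang, and Watanabe \cite{EFG}, who call the least possible difference the \emph{nef complexity}. Watanabe \cite{Wat} has classified the varieties of nef complexity less than two.

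The third counts degrees of rational curves. Let $X$ be a smooth Fano variety, and let its \emph{pseudo-index} $\iota$ be the least anticanonical degree of a rational curve. The generalized Mukai conjecture \cite{Muk,BCDD} asserts that
\[
\iota\cdot\rho(X)\le\dim X+\rho(X),
\]
with equality only for powers of $\PP^{\iota-1}$. A proof by Gromov--Witten theory appears in the recent preprint \cite{OAI}, and Li \cite{Li} has treated the case in which the two sides differ by one. For singular varieties, versions of the inequality are known in the toric, spherical, and ambiently smooth cases \cite{Cas,Fuj19,GHP,Pea}.

Much of the work in \cite{Gon,EFG,GHP,Pea} is motivated by the wish to relate the third bound to the first two. A direct reduction is impossible. On a del Pezzo surface of degree one, every effective decomposition of $-K_X$ has coefficient sum at most $1$, while $\iota\cdot\rho(X)=9$; see \cite{GHP,Pea}. We show that the relation is of another kind: the three quantities can be \emph{added}, and the bound still holds.

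\begin{definition}\label{def:main}
Let $(X,\Delta)$ be a projective log canonical pair. A \emph{decomposition} $\Sigma$ of $(X,\Delta)$ consists of:
\begin{enumerate}
\item an inequality $\Delta\ge\sum_i b_iB_i$, where $b_i\ge0$ and each $B_i$ is a non-zero effective $\QQ$-Cartier Weil divisor;
\item an equivalence $-(K_X+\Delta)\equiv\sum_j m_jM_j+A$, where $m_j\ge0$, each $M_j\not\equiv0$ is nef and Cartier, and $A$ is $\RR$-Cartier; and
\item a real number $\iota\ge0$ such that $A\cdot C\ge\iota$ for every rational curve $C\subset X$.
\end{enumerate}
The \emph{Mukai--Shokurov complexity} of $\Sigma$ is
\[
\mu(X,\Delta;\Sigma)\coloneqq\dim X+\rho(X)-\sum_i b_i-\sum_j m_j-\iota\cdot\rho(X).
\]
\end{definition}

Our main result is the following. It assumes neither smoothness nor $\QQ$-factoriality.

\begin{theorem}\label{thm:main}
Let $X$ be a variety of Fano type, let $(X,\Delta)$ be a log canonical pair, and let $\Sigma$ be a decomposition of $(X,\Delta)$. Then
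\begin{equation}\label{eq:main}
\sum_i b_i+\sum_j m_j+\iota\cdot\rho(X)\le\dim X+\rho(X).
\end{equation}
If, in addition, $(X,\Delta)$ is $\epsilon$-log canonical and
\[
\mu(X,\Delta;\Sigma)<\min\{\epsilon,\iota\},
\]
then $X$ is isomorphic to a product of projective spaces.
\end{theorem}

Each of the three bounds above is obtained, for varieties of Fano type, by keeping one term on the left of \eqref{eq:main}. The characterization in \cite[Theorem~1.4]{EFG} also follows, see Remark~\ref{rem:nef}. The threshold $\epsilon$ in the second assertion is sharp, see Example~\ref{ex:sharp}.

For a log Fano pair, let $\iota(X,\Delta)$ be the least degree of $-(K_X+\Delta)$ on a rational curve. Theorem~\ref{thm:main} replaces the non-negativity of Shokurov's complexity by a sharp positive lower bound.

\begin{corollary}\label{cor:log}
Let $(X,\Delta)$ be a $\QQ$-factorial dlt pair with $-(K_X+\Delta)$ ample, and let $|\Delta|$ be the sum of the coefficients of $\Delta$. Then
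\[
\dim X+\rho(X)-|\Delta|\ge\iota(X,\Delta)\cdot\rho(X).
\]
If the pair is klt and equality holds, then $X$ is a product of projective spaces.
\end{corollary}

For instance, a log Fano manifold whose reduced boundary has $k$ components satisfies $\rho(X)(\iota-1)\le\dim X-k$. Bounds of this type with $k=1$ were proposed and studied by Fujita \cite{Fuj14}. Without a boundary, the gap theorem gives the following.

\begin{corollary}\label{cor:fano}
Let $X$ be a klt Fano variety of pseudo-index $\iota$. Then $\rho(X)(\iota-1)\le\dim X$. Assume that equality holds, or that $X$ is canonical and $\rho(X)(\iota-1)>\dim X-1$. Then $X\simeq(\PP^{\iota-1})^{\rho(X)}$.
\end{corollary}

For terminal varieties with $\iota>\dim X$, this was proved by Fujino, Jovinelly, Lehmann, and Riedl \cite[Theorem~3.3]{FJLR}.

\medskip

Inequality \eqref{eq:main} comes from an existence theorem for rational curves, which needs no positivity assumption on $K_X+\Delta$. A \emph{rational cycle} is a non-zero effective $1$-cycle with integer coefficients whose components are rational curves.

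\begin{theorem}[{cf.~Theorem~\ref{thm:cycle}}]\label{thm:intro-cycle}
Let $X$ be a variety of Fano type, and let $V\subset N^1(X)_\QQ$ be a subspace of dimension $r\ge1$. Let $(X,\Delta)$ be a log canonical pair. Assume that $\Delta\ge\sum b_iB_i$ as in Definition~\ref{def:main}, with every $[B_i]\in V$. Then there is a connected rational cycle $\Gamma$ on $X$ such that no non-zero class in $V$ vanishes on all components of $\Gamma$, and
\[
-(K_X+\Delta)\cdot\Gamma\le\dim X+r-\sum_i b_i.
\]
\end{theorem}

The proof is a form of Mori's bend-and-break \cite{Mor} that keeps track of $r$ divisor classes at once. It does not use Gromov--Witten invariants. Consider the maps $f\colon\PP^1\to X$ with $f(0)$ and $f(\infty)$ fixed. For a divisor $D$, the product of the points of $f^*D$ is a function of $f$. Up to a constant, it depends only on the linear equivalence class of $D$. We show that all these functions degenerate together in codimension at most $r$, which makes a cycle $\Gamma$ split off at $0\in\PP^1$. This one degeneration has two effects. The function of $D$ degenerates only if $D$ is non-trivial on a component of $\Gamma$, and this gives the Mukai term. The function of $B_i$ degenerates only if a point of $f^*B_i$ tends to $0$, and this gives the Shokurov term.

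The partial compactification that we use is the space of based quasi-maps, familiar from geometric representation theory \cite{FM}. Related degeneration arguments appear in the optimal bend-and-break theorem of Jovinelly, Lehmann, and Riedl \cite{JLR}. Weighted constructions coming from the rescaling of $\PP^1$ appear in \cite{CT,OAI}. On singular varieties, our initial curves are supplied by a recent theorem of Xu \cite{Xu}.

\medskip

In the range of the gap theorem, the cycles $\Gamma$ join two general points and their components cannot split. We then conclude by the next result.

\begin{theorem}\label{thm:chain}
Let $X$ be a variety of Fano type and let $A$ be an ample $\RR$-divisor. Assume that $A\cdot C\ge\iota>0$ for every rational curve $C$. Assume that two general points of $X$ are joined by a chain of rational curves which have $A$-degree less than $2\iota$ and linearly independent numerical classes. Then $X$ is a product of projective spaces.
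\end{theorem}

This is a singular counterpart of Occhetta's characterization \cite{Occ}, with no hypothesis on anticanonical degrees. For chains of length one it is a theorem of Cho, Miyaoka, and Shepherd-Barron \cite{CMSB}, on which our proof relies.

We do not prove that $\mu(X,\Delta;\Sigma)<1$ forces $X$ to be toric, see Question~\ref{q:toric}. Note also that \eqref{eq:main} gives no upper bound for $\rho(X)$ when $\iota\le1$.

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} contains conventions and two lemmas on rational curves. In Section~\ref{sec:height}, we prove a version of Krull's height theorem for rational functions. In Section~\ref{sec:cycle}, we construct the cycle $\Gamma$. Section~\ref{sec:chain} is devoted to Theorem~\ref{thm:chain}. In Section~\ref{sec:proof}, we deduce Theorem~\ref{thm:main} and its corollaries, and discuss sharpness.

\section{Preliminaries}\label{sec:prelim}

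Our references are \cite{KM} for singularities of pairs and \cite{Kol} for rational curves. Weil divisors have integer coefficients, and boundaries have real coefficients. A pair is \emph{$\epsilon$-log canonical} if every prime divisor on or over $X$ has log discrepancy at least $\epsilon$. In particular, $\epsilon\le1$.

\subsubsection*{Varieties of Fano type}
A normal projective variety $X$ is of \emph{Fano type} if there is a klt pair $(X,\Delta_0)$ with $-(K_X+\Delta_0)$ ample. We use the following standard facts, see \cite{KM,BCHM} and \cite[\S2]{PS}.

\begin{itemize}[leftmargin=2em]
\item The cone $\overline{\mathrm{NE}}(X)$ is generated by finitely many rational curves.
\item Nef $\QQ$-Cartier divisors are semiample. In particular, numerical and $\QQ$-linear equivalence agree.
\item A general fiber of a contraction of $X$ is of Fano type.
\item There is a small $\QQ$-factorialization of $X$, and it is of Fano type.
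\item If $X$ is $\QQ$-factorial, one can run a terminating $D$-MMP for any divisor $D$. All models in it are $\QQ$-factorial and of Fano type.
\end{itemize}

\subsubsection*{Free curves in the smooth locus}
We will use the following theorem.

\begin{theorem}[{\cite[Theorem~1.1]{Xu}}]\label{thm:xu}
If $F$ is a klt Fano variety, then there is a non-constant free morphism $\PP^1\to F_\reg$.
\end{theorem}

\begin{lemma}\label{lem:free}
Let $X$ be $\QQ$-factorial and of Fano type. Let $D_1,\dots,D_m$ be divisors that are not numerically trivial. Then there is a free rational curve in $X_\reg$ whose class $\beta$ satisfies $D_j\cdot\beta\ne0$ for all $j$.
\end{lemma}

\begin{proof}
First consider one divisor $D$. After changing its sign, we may assume that $-D$ is not pseudo-effective. A $(-D)$-MMP $X\dashrightarrow X'$ ends with a fibration $X'\to Y$ of relative Picard number one, on which the transform $D'$ of $D$ is relatively ample. As $X'$ is klt and $-K_{X'}$ is big, a general fiber $F$ is a klt Fano variety.

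The variety $X'$ is smooth along $F_\reg$, and $F_\reg$ has trivial normal bundle. So the curve given by Theorem~\ref{thm:xu} is free in $X'_\reg$, and it has positive $D'$-degree. Outside a closed subset of codimension at least two, $X'\dashrightarrow X$ is an open immersion. A general deformation of the curve avoids this subset \cite[II.3.7]{Kol}. It therefore gives a free curve in $X_\reg$ of non-zero $D$-degree.

Now let $\beta_j$ be the class obtained from $D_j$. Free curves can be moved through a common general point, and a tree of free curves smooths to a free curve \cite[II.7.6]{Kol}. Hence $\sum e_j\beta_j$ is the class of a free curve in $X_\reg$ for all positive integers $e_j$. A general choice of the $e_j$ works.
\end{proof}

\subsubsection*{Curves with prescribed contact}
The next lemma says that each contact with a divisor at $0\in\PP^1$ imposes a condition, provided the curve passes through a very general point.

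\begin{lemma}\label{lem:contact}
Let $W$ be a smooth projective variety and let $E$ be a reduced simple normal crossing divisor. There is a countable union of proper closed subsets of $W$, containing $E$, such that every closed point $y$ outside it has the following property.

Let $k\supset\CC$ be an algebraically closed field and let $h\colon\PP^1_k\to W_k$ be a morphism with $h(\infty)=y$. Let $\CC(h)$ be the residue field of the corresponding point of $\Mor(\PP^1,W)$. Then
\[
\trdeg_\CC\CC(h)\le-\deg h^*(K_W+E)+\#\big(h^{-1}(E)\setminus\{0\}\big).
\]
\end{lemma}

\begin{proof}
Consider the morphisms with $h(\infty)\notin E$. Divide them into countably many smooth irreducible locally closed families $T$, on each of which the right-hand side takes a constant value $\delta$. We claim that $\dim T\le\dim W+\delta$ whenever evaluation at $\infty$ is dominant on $T$. The lemma then follows by discarding the closures of the non-dominant images, and the closures of the loci where the fiber dimension of a dominant evaluation jumps.

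Let $h\in T$ be general. Let $p_1,\dots,p_m$ be the points of $h^{-1}(E)\setminus\{0\}$, and put
\[
\mathcal F\coloneqq h^*T_W(-\log E)+dh\big(T_{\PP^1}(-[0])\big)\subset h^*T_W.
\]
The differential $dh$ maps $T_{\PP^1}(-[0]-\sum[p_j])$ into $h^*T_W(-\log E)$. Hence $\deg\mathcal F\le\delta$.

Near $h$, the contact points vary holomorphically and the contact orders are constant. If $z$ is a local equation of a component of $E$, then near a contact point $p$ we have $z\circ h=u\cdot(t-p)^c$, with $u$ a unit. Let $\xi\in H^0(h^*T_W)$ be tangent to $T$, and let $\dot p$ be the induced velocity of $p$. Differentiating shows that $\xi+\dot p\,dh(\partial_t)$ is logarithmic at $p$. If $p=0$, then $\dot p=0$ because $h$ is general. Therefore the tangent space of $T$ lies in $H^0(\mathcal F)$.

By dominance and generic smoothness, these sections generate $\mathcal F$ at $\infty$. So $\mathcal F$ is a sum of line bundles of non-negative degree, and
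\[
\dim T\le h^0(\mathcal F)=\dim W+\deg\mathcal F\le\dim W+\delta.\qedhere
\]
\end{proof}

\section{A height theorem for rational functions}\label{sec:height}

By Krull's theorem, $r$ homogeneous regular functions of positive degree on a cone vanish together in codimension at most $r$. We need a version in which poles are allowed.

\begin{lemma}\label{lem:height}
Let $R=\bigoplus_{j\ge0}R_j$ be a finitely generated graded domain with $R_0=\CC$, and let $K$ be its fraction field. Let $s_1,\dots,s_m\in K^*$, with $m\ge1$, be homogeneous of non-zero degrees. Assume that they span a subspace of dimension at most $r$ in $(K^*/\CC^*)\otimes\QQ$. Then there is a discrete valuation $\val\colon K^*\to\mathbb Z$, non-negative on $R$, such that:
\begin{enumerate}
\item $\val(s_j)\ne0$ for every $j$; and
\item the center of $\val$ on $R$ has height at most $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
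We construct normal graded domains $R^{(0)},R^{(1)},\dots$. The ring $R^{(0)}$ is the normalization of $R$. The ring $R^{(k+1)}$ will be the normalization of $R^{(k)}/\mathfrak p_k$ for a homogeneous prime $\mathfrak p_k$ of height one. All these rings are non-negatively graded, so their units have degree zero.

Let $\nu_k\colon K^*\to\mathbb Z^k$ be the composite of the valuations of $\mathfrak p_0,\dots,\mathfrak p_{k-1}$, where $\mathbb Z^k$ is ordered lexicographically. Its residue field is the fraction field of $R^{(k)}$. Its center on $R$ has height $k$, because $R^{(k)}$ is a finite $R$-algebra of dimension $\dim R-k$.

Suppose that $\nu_k(s_j)=0$ for some $j$. The residue of $s_j$ is then non-zero and homogeneous of non-zero degree, so it is not a unit of $R^{(k)}$. By normality, it has a zero or a pole along a prime of height one. This prime is homogeneous, and we take it as $\mathfrak p_k$. Then $\nu_{k+1}(s_j)\ne0$.

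At each step, the kernel of $\nu_k$ on the span of the $s_j$ becomes strictly smaller. Hence, for some $k\le r$, we have $\nu_k(s_j)\ne0$ for all $j$. After inverting some of the $s_j$, we may assume that all these values are positive. Localize $R[s_1,\dots,s_m]$ at the center of $\nu_k$. Any discrete valuation ring of $K$ that dominates this Noetherian local domain has the required properties.
\end{proof}

\section{Rational cycles of small log degree}\label{sec:cycle}

In this section, we prove Theorem~\ref{thm:intro-cycle} in a refined form, which is needed for the gap theorem. We first fix the family of curves to be broken.

\begin{notation}\label{not:setup}
Let $X$, $\Delta$, $B_i$, $b_i$, $V$, and $r$ be as in Theorem~\ref{thm:intro-cycle}. Assume that $X$ is $\QQ$-factorial, and set $n=\dim X$. Fix a klt pair $(X,\Delta_0)$ with $A_0\coloneqq-(K_X+\Delta_0)$ ample.

There are finitely many numerical classes of curves of $A_0$-degree at most $n+r$. For each set $\Xi$ of such classes with $V\cap\Xi^\perp\ne0$, including the empty set, choose a Weil divisor whose class is a non-zero element of $V\cap\Xi^\perp$. Let $\mathcal D$ be the finite set consisting of these divisors and the $B_i$.

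By Lemma~\ref{lem:free}, there is a free curve in $X_\reg$ whose class $\beta$ satisfies $D\cdot\beta\ne0$ for all $D\in\mathcal D$. Let $\mathcal H$ be its connected component in the space of free morphisms $\PP^1\to X_\reg$. It is smooth of dimension $-K_X\cdot\beta+n$. Let $\Omega\subset X\times X$ be the closure of the image of $\mathcal H$ under $f\mapsto(f(0),f(\infty))$. Write
\[
\dim\Omega=n+d,\qquad d\le n.
\]

Let $\psi\colon W\to X$ be a projective resolution. Let $E=\sum E_l$ be any reduced simple normal crossing divisor that contains the exceptional locus and the preimage of $\Supp(\Delta+\Delta_0)$. For $\Theta\in\{0,\Delta,\Delta_0\}$, the log discrepancies $a_\Theta(E_l)$ are given by
\[
K_W+E=\psi^*(K_X+\Theta)+\sum_l a_\Theta(E_l)E_l.
\]
We call $y\in X$ \emph{very general} if $y\notin\psi(E)$ and $\psi^{-1}(y)$ has the property in Lemma~\ref{lem:contact}. Note that $\mathcal D$ and $\mathcal H$ do not depend on $(W,E)$.
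\end{notation}

\begin{theorem}\label{thm:cycle}
In Notation~\ref{not:setup}, let $f_0\in\mathcal H$, and put $x=f_0(0)$ and $y=f_0(\infty)$. Assume that $y$ is very general, and that neither $x$ nor $y$ lies in the support of a member of $\mathcal D$. Then there are a connected rational cycle $\Gamma$ on $X$ and a point $w\in W$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $x$ and $\psi(w)$ lie on $\Gamma$;
\item no non-zero class in $V$ vanishes on all components of $\Gamma$; and
\item we have
\begin{equation}\label{eq:cycle}
-(K_X+\Delta)\cdot\Gamma+\sum_i b_i+\sum_{E_l\ni w}a_\Delta(E_l)\le d+r.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The argument has six steps.

\medskip
{\bf Step 1.} {\it We place the curves joining $x$ and $y$ in an affine cone.}

Let $\mathcal M$ be an irreducible component of $\{f\in\mathcal H\mid f(0)=x,\ f(\infty)=y\}$, with its reduced structure. Then
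\begin{equation}\label{eq:dimM}
\dim\mathcal M\ge\dim\mathcal H-\dim\Omega=-K_X\cdot\beta-d.
\end{equation}
Embed $X$ in $\PP^N$ so that $y=[1:0:\dots:0]$. Let $H$ be the divisor of the first coordinate, and let $e=H\cdot\beta$. Each $f\in\mathcal M$ has a unique expression
\[
f(t)=[P_0(t):\dots:P_N(t)]
\]
by polynomials without common root, with $P_0$ monic of degree $e$ and $\deg P_j<e$ for $j>0$. The coefficients embed $\mathcal M$ as a locally closed subvariety of $\mathbb A^{(N+1)e}$. Let $R$ be the coordinate ring of its closure.

The group $\CC^*$ acts on $\mathcal M$ by $(\lambda\cdot f)(t)=f(t/\lambda)$. For $a<e$, the coefficient of $t^a$ in $P_j$ has weight $e-a>0$. Thus $R$ is non-negatively graded, with $R_0=\CC$.

\medskip
{\bf Step 2.} {\it We choose a degeneration of codimension at most $r$.}

Let $D$ be a Weil divisor whose support misses $x$ and $y$. Every $f\in\mathcal M$ takes values in $X_\reg$. Hence $f^*D=\sum_j e_j[t_j]$ with $e_j\in\mathbb Z$ and $t_j\ne0,\infty$. The formula
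\[
s_D(f)\coloneqq\prod_j t_j^{e_j}
\]
defines a non-zero rational function on $\mathcal M$, homogeneous of degree $D\cdot\beta$.

We have $s_{D+D'}=s_Ds_{D'}$. If $D$ is the divisor of a rational function $\varphi$, then $s_D$ is the constant $\varphi(x)/\varphi(y)$. Numerical and $\QQ$-linear equivalence agree on $X$, so the functions $s_D$ with $D\in\mathcal D$ span a subspace of dimension at most $r$ in $(\CC(\mathcal M)^*/\CC^*)\otimes\QQ$. Lemma~\ref{lem:height} gives a discrete valuation, whose center on $R$ has height at most $r$, such that
\begin{equation}\label{eq:val}
\val(s_D)\ne0\qquad\text{for all }D\in\mathcal D.
\end{equation}

Complete and extend the valuation ring to $\OO=k[[\varpi]]$, where $k\supset\CC$ is algebraically closed. From now on, $f=[P_0:\dots:P_N]$ denotes the generic map of $\mathcal M$, defined over the fraction field of $\OO$. We have $P_j\in\OO[t]$. After a finite extension, we may assume that the points of $f^*D$ are rational over this field, for each of the finitely many divisors $D$ used below.

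Write the reductions modulo $\varpi$ as $\overline P_j=Q\cdot P'_j$, with $Q$ monic and the $P'_j$ without common root. Then
\[
h\coloneqq[P'_0:\dots:P'_N]\colon\PP^1_k\to X_k
\]
satisfies $h(\infty)=y$. It may be constant. Let $\tilde h$ be its lift to $W_k$, and put $c_{l,p}\coloneqq\ord_p\tilde h^*E_l$. Let $\Pi\subset\mathbb A^1(k)\setminus\{0\}$ be the finite set of non-zero points that are roots of $Q$ or lie in $\tilde h^{-1}(E)$.

\medskip
{\bf Step 3.} {\it We describe the cycles that split off, and show that no member of $\mathcal D$ is trivial on all components of the cycle at $0$.}

The rational map $\PP^1_\OO\dashrightarrow X_k$ given by $f$ is defined away from the roots of $Q$ in the closed fiber. Resolve it by blowing up closed points:
\[
\PP^1_\OO\xleftarrow{\ \sigma\ }S\xrightarrow{\ g\ }X_k.
\]
The closed fiber of $S$ is $C_0+\sum_pT_p$, where $C_0$ is the strict transform of $\PP^1_k$ and $T_p$ lies over $p$. We have $g|_{C_0}=h$. Put $\Gamma_p\coloneqq g_*T_p$. Each $\Gamma_p$ is zero or a connected rational cycle, and
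\begin{equation}\label{eq:beta}
\beta\equiv h_*[\PP^1]+\sum_p\Gamma_p.
\end{equation}

Let $D$ be a Weil divisor whose support misses $y$, and write $f^*D=\sum e_j[t_j]$. Since $g$ sends the point $\infty$ of $C_0$ to $y$, all $t_j$ lie in $\OO$. For $p\in\mathbb A^1(k)$, define
\[
n_p(D)\coloneqq\sum_{t_j\equiv p\bmod\varpi}e_j\in\mathbb Z.
\]
The $\QQ$-divisor $g^*D$ does not contain $C_0$. It is therefore a disjoint sum of parts, one for each $p$. Intersect the part belonging to $p$ with the closed fiber. Vertical components contribute zero, so we obtain
\begin{equation}\label{eq:np}
n_p(D)=D\cdot\Gamma_p+\ord_ph^*D.
\end{equation}
We extend $n_p$ and \eqref{eq:np} linearly to $\RR$-divisors. Note that $n_p$ is non-negative on effective divisors. Taking $D=H$ gives $H\cdot\Gamma_p=\ord_pQ$. So $\Gamma_p\ne0$ exactly when $p$ is a root of $Q$.

Suppose that some $D\in\mathcal D$ has degree zero on every component of $\Gamma_0$. Let $\overline D$ be the closure of $f^*D$ in $\PP^1_\OO$. The divisor $g^*D-\sigma^*\overline D$ is $\sigma$-exceptional, and it has degree zero on every exceptional curve over $0$. By negative definiteness, it vanishes over $0$. Now $g$ contracts the strict transform of the section $\{t=0\}$ to the point $x\notin\Supp D$. Hence
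\[
0=\overline D\cdot\{t=0\}=\sum_je_j\val(t_j)=\val(s_D).
\]
This contradicts \eqref{eq:val}. In particular, $\Gamma_0\ne0$. Its support is $g(\sigma^{-1}(0))$, so it contains $x$ and $h(0)$.

\medskip
{\bf Step 4.} {\it We attach an integer $I_p$ to each point $p$, and show that $I_p\ge1$ for $p\in\Pi$.}

For $p\in\mathbb A^1(k)$, set
\[
I_p\coloneqq-K_X\cdot\Gamma_p+\sum_lc_{l,p}\,a_0(E_l).
\]
Represent $K_X$ and $K_W$ by the divisors of one rational $n$-form that is regular and non-zero at $y$. By \eqref{eq:np},
\[
I_p=\ord_p\tilde h^*(K_W+E)-n_p(K_X).
\]
Both terms are integers, so $I_p$ is an integer.

Let $\Theta$ be $\Delta$ or $\Delta_0$. Then $\psi^*\Theta=\sum_l(a_0(E_l)-a_\Theta(E_l))E_l$, and \eqref{eq:np} gives
\begin{equation}\label{eq:Ip}
I_p=-(K_X+\Theta)\cdot\Gamma_p+n_p(\Theta)+\sum_lc_{l,p}\,a_\Theta(E_l).
\end{equation}
For $\Theta=\Delta_0$, all three terms are non-negative. If $p$ is a root of $Q$, the first is positive because $A_0$ is ample. If $\tilde h(p)\in E$, the third is positive because $(X,\Delta_0)$ is klt. Therefore $I_p\ge1$ for all $p\in\Pi$.

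\medskip
{\bf Step 5.} {\it We count parameters and show that $I_0\le d+r$.}

The coefficients of the $\overline P_j$ generate the residue field of the center of $\val$ on $R$. By \eqref{eq:dimM}, this field has transcendence degree at least $-K_X\cdot\beta-d-r$.

The same field is contained in the field generated over $\CC(\tilde h)$ by the points of $\Pi$. The points of $\tilde h^{-1}(E)$ are algebraic over $\CC(\tilde h)$. Each remaining point of $\Pi$ adds at most one to the transcendence degree. Lemma~\ref{lem:contact} and \eqref{eq:beta} now give
\begin{align*}
-K_X\cdot\beta-d-r
&\le-\deg\tilde h^*(K_W+E)+\#\Pi\\
&=-\deg h^*K_X-\sum_{p,l}c_{l,p}\,a_0(E_l)+\#\Pi\\
&=-K_X\cdot\beta-I_0-\sum_{p\in\Pi}(I_p-1).
\end{align*}
By Step 4, we get $I_0\le d+r$.

\medskip
{\bf Step 6.} {\it We check that $\Gamma=\Gamma_0$ and $w=\tilde h(0)$ satisfy \textup{(i)--(iii)}.}

Property (i) was shown in Step 3.

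By \eqref{eq:Ip} with $\Theta=\Delta_0$, we have $A_0\cdot\Gamma\le I_0\le n+r$. So the set $\Xi$ of classes of components of $\Gamma$ is one of the sets considered in Notation~\ref{not:setup}. If $V\cap\Xi^\perp\ne0$, then some member of $\mathcal D$ is trivial on all components of $\Gamma$. This is excluded by Step 3, and (ii) follows.

Write $f^*B_i=\sum e_j[t_j]$, with $e_j>0$ and $t_j\in\OO$. By \eqref{eq:val}, some $t_j$ is not a unit, so $n_0(B_i)\ge1$. Hence $n_0(\Delta)\ge\sum b_i$. Also, $c_{l,0}\ge1$ whenever $w\in E_l$, and $a_\Delta(E_l)\ge0$ for all $l$. Thus (iii) follows from Step 5 and \eqref{eq:Ip} with $\Theta=\Delta$.

So far, $\Gamma$ and $w$ are defined over $k$. Spread them out over a finitely generated $\CC$-subalgebra of $k$ and take a general closed fiber. This preserves the rationality, numerical classes, and incidences of the components. It also preserves the set of $E_l$ containing $w$. We obtain the required objects over $\CC$.
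\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-cycle}]
Pull all the data back to a small $\QQ$-factorialization. The push-forward of a cycle with the required properties has them too. So we may assume that $X$ is $\QQ$-factorial.

Evaluation at $\infty$ is dominant on $\mathcal H$. Choose $f_0\in\mathcal H$ such that $f_0(\infty)$ is very general and avoids the members of $\mathcal D$. After a translation of the parameter, $f_0(0)$ also avoids them. Now apply Theorem~\ref{thm:cycle}, and use $d\le n$.
\end{proof}

\section{Varieties connected by short curves}\label{sec:chain}

In this section, we prove Theorem~\ref{thm:chain}. Let $X$ be a normal projective variety with an ample $\RR$-divisor $A$, such that $A\cdot C\ge\iota>0$ for every rational curve $C$. The same bound holds on any variety that maps finitely to $X$, if we pull $A$ back.

We call a rational curve \emph{short} if its $A$-degree is less than $2\iota$. A limit of short curves is a rational cycle of degree less than $2\iota$, so it is irreducible and reduced. Thus short curves form finitely many unsplit families.

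By \cite[Theorem~0.1]{CMSB}, a normal projective variety with a closed, maximal, unsplit, doubly dominant irreducible family of rational curves is a projective space, and the family is that of lines. We use the following special case.

\begin{theorem}[{\cite{CMSB}}]\label{thm:cmsb}
If two general points of $X$ lie on a short curve, then $X$ is a projective space and these curves are lines.
\end{theorem}

The next lemma is an argument of H\"oring and Novelli \cite{HN}, adapted to our setting.

\begin{lemma}\label{lem:bundle}
Let $U$ be a normal projective variety with a finite morphism to $X$. Let $U\to\PP^1$ be a surjective morphism whose general fiber is $\PP^m$, with $m\ge1$. If the lines in that fiber are short, then $U$ is a $\PP^m$-bundle over $\PP^1$.
\end{lemma}

\begin{proof}
Let $U_0$ be any fiber. As $U\times_{\PP^1}U$ is flat over $\PP^1$, any two points of $U_0$ lie on a limit of lines. This limit is a short curve in $U_0$. Hence $U_0$ is irreducible. By Theorem~\ref{thm:cmsb}, the normalization $\widetilde U_0$ of its reduction is $\PP^m$, and a general line maps birationally onto a limit of lines.

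With respect to an ample line bundle on $U$, the variety $\widetilde U_0$ therefore has the same Hilbert polynomial as a general fiber. By flatness, so does $U_0$. The leading coefficients show that $U_0$ is generically reduced. It is then reduced, being a Cartier divisor on a normal variety. Equality of the Hilbert polynomials now forces $\widetilde U_0=U_0$. So $U\to\PP^1$ is smooth with fibers $\PP^m$. It is a projective bundle by Tsen's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
We use induction on $n=\dim X$, and write $\rho=\rho(X)$. The numerical argument in Step 1 is standard for unsplit families, cf.~\cite{BCDD,Occ}.

\medskip
{\bf Step 1.} {\it We obtain two contractions from the chains.}

For the class $\gamma$ of a short curve, let $R_\gamma\subset X\times X$ be the set of pairs that lie on a rational curve of class $\gamma$. It is closed, because these curves form unsplit families.

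Let $(a,b)\colon T\to R_\gamma$ be a morphism from a smooth projective curve. After a finite base change, $a$ and $b$ come from two sections of a $\PP^1$-bundle over $T$ whose fibers map to curves of class $\gamma$. Two sections differ numerically by a multiple of a fiber. Hence
\begin{equation}\label{eq:sections}
b_*T-a_*T\in\RR\gamma.
\end{equation}

By hypothesis, there are linearly independent classes $\gamma_1,\dots,\gamma_k$ of short curves such that
\[
\mathcal B\coloneqq\{(x_0,\dots,x_k)\mid(x_{i-1},x_i)\in R_{\gamma_i}\text{ for all }i\}
\]
surjects onto $X\times X$ by $(x_0,x_k)$. Let $T\subset\mathcal B$ be a curve on which $x_0$ is constant. By \eqref{eq:sections}, we have $(x_k)_*T\equiv\sum a_i\gamma_i$. If $x_j$ is the first non-constant coordinate on $T$, then $a_j>0$ and $a_i=0$ for $i<j$.

It follows that $\mathcal B\to X\times X$ is finite. Every curve of $X$ is dominated by such a $T$. So the $\gamma_i$ form a basis of $N_1(X)$, we have $k=\rho$, and the first non-zero coordinate of any curve in this basis is positive. Reading the chains backwards, the last non-zero coordinate is positive as well.

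Let $H_1,\dots,H_\rho$ be the dual basis. Then $H_1$ is nef. Let $\phi\colon X\to Y$ be its contraction, and put $m=\dim Y\ge1$. As $\overline{\mathrm{NE}}(X)$ is generated by finitely many curves, the class $\sum_{i\ge2}t^iH_i$ is nef for large integers $t$ and vanishes only on the ray of $\gamma_1$. Let $\pi\colon X\to X_1$ be the contraction of this ray. The morphism $(\phi,\pi)$ is finite.

If $\rho=1$, we are done by Theorem~\ref{thm:cmsb}. From now on, assume that $\rho\ge2$.

\medskip
{\bf Step 2.} {\it We identify the general fibers of $\phi$ and $\pi$.}

Fix a general point $x_0$, and let $F$ be the fiber of $\phi$ through it. Among the chains starting at $x_0$, choose an irreducible component $\mathcal B_0\subset\mathcal B$ that dominates $X$. Let $Z$ be the image of $\mathcal B_0$ under $x_1$. Since $\phi(x_1)=\phi(x_\rho)$, the variety $Z$ dominates $Y$.

Let $Z'$ be the union of the rational curves of class $\gamma_1$ through $x_0$. Every irreducible component of $Z'$ contains $x_0$. By \eqref{eq:sections}, $Z'$ is finite over $Y$. Therefore $Z$ is a component of $Z'$. It has dimension $m$ and contains $x_0$.

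The fiber of $\mathcal B_0\to Z$ over $x_0$ has dimension at least $n-m$. It maps finitely to $F$ by $x_\rho$, and hence maps onto $F$. So two general points of $F$ are joined inside $F$ by chains with classes $\gamma_2,\dots,\gamma_\rho$. By induction, $F$ is a product of projective spaces.

In such a product, a short curve is a line in one of the rulings, and a chain joining two general points must use every ruling. Hence $F$ has $\rho-1$ factors, and their lines have classes $\gamma_2,\dots,\gamma_\rho$.

The fibers of $\pi$ are finite over $Y$, and the fiber through $x_0$ contains $Z$. So $\pi$ is equidimensional of relative dimension $m$, and $Z$ is a general fiber. By Theorem~\ref{thm:cmsb}, a general fiber of $\pi$ is $\PP^m$, with lines of class $\gamma_1$. Moreover, $F\to X_1$ is finite and surjective.

\medskip
{\bf Step 3.} {\it We show that $\pi$ becomes trivial after base change to $F$.}

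Let $P$ be the normalization of the component of $X\times_{X_1}F$ that dominates $F$. Let $q\colon P\to X$ and $p\colon P\to F$ be the projections. Then $q$ is finite and surjective, and $p$ is equidimensional with general fiber $\PP^m$.

Let $\ell$ be a general line in any one of the rulings of $F$. The universal family of such lines is smooth over $F$. So $P_\ell\coloneqq p^{-1}(\ell)$ is normal of pure dimension $m+1$, and it is irreducible by equidimensionality. By Lemma~\ref{lem:bundle},
\[
P_\ell\simeq\PP_\ell\Big(\bigoplus_{j=0}^m\OO(e_j)\Big),\qquad0=e_0\le\dots\le e_m.
\]
The pull-back of $H_1$ to $P_\ell$ is nef and relatively ample. It is not big, since $\dim Y=m$. So it is a positive multiple of the tautological class, and $\sum e_j=0$. Therefore $P_\ell\simeq\PP^m\times\ell$, and the morphism to $Y$ factors through the first projection.

Let $P\to Y'\to Y$ be the Stein factorization of $\phi\circ q$. A general fiber $G$ of $P\to Y'$ is normal and irreducible, and $G\to F$ is finite and surjective. The morphism $P_\ell\to Y'$ factors through a finite surjection $\PP^m\to Y'$. So, for general $G$ and $\ell$, the scheme $G\times_F\ell$ is a disjoint union of copies of $\ell$.

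Every prime divisor of $F$ meets the general line of some ruling. Hence $G\to F$ is \'etale in codimension one. As $F$ is smooth and simply connected, $G\to F$ is an isomorphism. It follows that the finite morphism $P\to Y'\times F$ is birational, and so it is an isomorphism. A general fiber of $p$ shows that $Y'\simeq\PP^m$.

\medskip
{\bf Step 4.} {\it We show that $q$ is an isomorphism.}

The variety $P=Y'\times F$ is a product of $\rho$ projective spaces. A line in its $i$-th ruling pushes forward to $\gamma_i$. This is clear for $i=1$. For $i\ge2$, the two classes have $H_1$-degree zero and the same image under $\pi_*$, so they agree. Thus $q^*H_i$ is the hyperplane class of the $i$-th factor. Moreover, $q$ maps each line birationally onto its image, since otherwise the image would have $A$-degree less than $\iota$.

For general $s\in F$, the map $q$ identifies $Y'\times\{s\}$ with a fiber of $\pi$. For general $u\in Y'$, it maps $\{u\}\times F$ finitely onto a general fiber of $\phi$. By Step 2, this is a map between products of projective spaces that matches the hyperplane classes of the factors. So it is an isomorphism too.

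Suppose that $\deg q>1$. Then $P\times_XP$ has a component $\mathcal R$, other than the diagonal, that dominates both factors. Let $((u,s),(u',s'))$ be a general point of $\mathcal R$. The identifications above give an automorphism of $Y'$ over $Y$ sending $u$ to $u'$. They also give an automorphism of $F$ over $X_1$ sending $s$ to $s'$. There are only finitely many automorphisms of either kind. Hence $\mathcal R$ is the graph of an automorphism $\alpha\ne\mathrm{id}$ of $P$, of finite order, with $q\circ\alpha=q$.

The automorphism $\alpha$ fixes each class $q^*H_i$. So it acts on each factor separately, by a diagonalizable projective transformation. In a factor where it is non-trivial, take the line spanned by two eigenvectors with different eigenvalues. In each other factor, take a fixed point. We obtain a line of $P$ on which $\alpha$ acts non-trivially. Then $q$ is not birational on this line, a contradiction.

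So $q$ is finite and birational. Since $X$ is normal, $X\simeq P$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first record a finer form of \eqref{eq:main}, in which the Picard number is replaced by the dimension of a span.

\begin{theorem}\label{thm:fine}
Let $X$, $\Delta$, and $\Sigma$ be as in Theorem~\ref{thm:main}. Let $V\subset N^1(X)_\QQ$ be a subspace of dimension $r\ge1$ that contains the classes of all $B_i$ and $M_j$. Then
\[
\sum_ib_i+\sum_jm_j+\iota\,r\le\dim X+r.
\]
\end{theorem}

\begin{proof}
Let $\Gamma$ be the cycle of Theorem~\ref{thm:intro-cycle}. It has at least $r$ components, so $A\cdot\Gamma\ge\iota r$. Each $M_j$ is nef, Cartier, and non-trivial on some component, so $M_j\cdot\Gamma\ge1$. Hence $-(K_X+\Delta)\cdot\Gamma\ge\sum m_j+\iota r$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Inequality \eqref{eq:main} is Theorem~\ref{thm:fine} for $V=N^1(X)_\QQ$.

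Write $n=\dim X$, $\rho=\rho(X)$, and $\mu=\mu(X,\Delta;\Sigma)$. Assume that $(X,\Delta)$ is $\epsilon$-log canonical and $\mu<\min\{\epsilon,\iota\}$. Then $\iota>0$ and $\mu<1$. As $\overline{\mathrm{NE}}(X)$ is generated by finitely many rational curves, $A$ is ample.

Let $\tau\colon X'\to X$ be a small $\QQ$-factorialization. We use Notation~\ref{not:setup} on $X'$, with $V=\tau^*N^1(X)_\QQ$. Take any cycle and point $w$ given by Theorem~\ref{thm:cycle}, and let $\Gamma$ be the push-forward of the cycle to $X$. Its components span $N_1(X)$. Since $M_j\cdot\Gamma\ge1$, inequality \eqref{eq:cycle} gives
\begin{equation}\label{eq:slack}
(A\cdot\Gamma-\iota\rho)+(n-d)+\sum_{E_l\ni w}a_\Delta(E_l)\le\mu.
\end{equation}
The three terms on the left are non-negative. We draw one conclusion from each.
\begin{enumerate}[label=(\alph*)]
\item Since $\mu<\iota$, the cycle $\Gamma$ has exactly $\rho$ components. They are short, and their classes are linearly independent.
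\item Since $\mu<1$, we have $d=n$. That is, $\mathcal H$ dominates $X'\times X'$.
\item Since $\mu<\epsilon$, we have $w\notin E$.
\end{enumerate}

Let $\mathcal C\subset X\times X$ be the set of pairs joined by a chain of short curves with linearly independent classes. It is closed, because there are finitely many unsplit families of short curves. By Theorem~\ref{thm:chain}, it suffices to show that $\mathcal C=X\times X$.

Suppose not, and fix a general point $x\in X'$. The fiber of $\mathcal C$ over $\tau(x)$ is a proper closed subset of $X$, so it is contained in an effective Cartier divisor $G$. Choose $(W,E)$ so that $E$ also contains the preimage of $G$. This does not change $\mathcal D$ or $\mathcal H$.

By (b), there is $f_0\in\mathcal H$ such that $f_0(0)=x$, and $f_0(\infty)$ is very general and avoids the members of $\mathcal D$. Apply Theorem~\ref{thm:cycle} to $f_0$. The connected cycle $\Gamma$ contains $\tau(x)$ and $\tau(\psi(w))$. By (a), this pair of points lies in $\mathcal C$. Hence $\tau(\psi(w))\in G$, and so $w\in E$. This contradicts (c).
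\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
For small $\delta>0$, the pair $(X,(1-\delta)\Delta)$ is klt and log Fano. So $X$ is of Fano type. Apply Theorem~\ref{thm:main} with $A=-(K_X+\Delta)$, taking the $B_i$ to be the components of $\Delta$. For the last assertion, note that $\iota(X,\Delta)>0$ and that a klt pair is $\epsilon$-log canonical for some $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
Take $\Delta=0$ and $A=-K_X$, so that $\mu=n-\rho(\iota-1)$. The inequality is \eqref{eq:main}.

In both cases of the second assertion, we have $\mu<1$, and so $\iota>1$. In the canonical case we may take $\epsilon=1$. Theorem~\ref{thm:main} therefore gives $X\simeq\prod_{i=1}^\rho\PP^{n_i}$. Then $\iota=1+\min n_i$, and $\mu=\sum(n_i+1-\iota)$ is a sum of non-negative integers. As $\mu<1$, all $n_i$ equal $\iota-1$.
\end{proof}

\begin{remark}\label{rem:nef}
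In the setting of \cite[Theorem~1.4]{EFG}, the variety $X$ is of Fano type, $(X,\Delta)$ is klt, and $-(K_X+\Delta)\equiv\sum m_jM_j$ with $m_j>0$. Suppose that $\sum m_j=\dim X+\rho(X)$.

By Theorem~\ref{thm:fine}, the $M_j$ span $N^1(X)$. Say that $M_1,\dots,M_\rho$ form a basis. Put $\iota=\min m_j$, and move $A=\iota(M_1+\dots+M_\rho)$ out of the sum $\sum m_jM_j$. Every curve has $A$-degree at least $\iota$, and the resulting decomposition has $\mu=0$. So Theorem~\ref{thm:main} recovers the conclusion that $X$ is a product of projective spaces.
\end{remark}

\begin{example}\label{ex:sharp}
We show that the inequality and the threshold $\epsilon$ in Theorem~\ref{thm:main} are sharp.
\begin{enumerate}
\item Let $X=\prod\PP^{n_i}$, with hyperplane classes $H_i$, and let $0<\iota\le1+\min n_i$. Form $\Delta$ from general members of each $|H_i|$, with small coefficients adding up to $n_i+1-\iota$. With $A=\iota\sum H_i$, we have $\mu=0$.

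\item A smooth quadric of dimension at least three, with $\Delta=0$ and $A=-K_X$, has $\mu=1=\epsilon<\iota$.

\item Let $X=\mathbb F_1$, with negative section $C$ and fiber $F$. For $0\le\epsilon\le\frac12$, put
\[
\Delta=(1-\epsilon)C+(1-2\epsilon)F.
\]
The pair is $\epsilon$-log canonical, and $A=-(K_X+\Delta)\equiv(1+\epsilon)(C+2F)$. Hence $\iota=1+\epsilon$ and $\mu=\epsilon$. The case $\epsilon=0$ shows that equality in \eqref{eq:main} need not give a product when the pair is not klt.
\end{enumerate}
\end{example}

The surface in the last example is toric. This suggests the following question, which we leave open.

\begin{question}\label{q:toric}
In the setting of Theorem~\ref{thm:main}, does $\mu(X,\Delta;\Sigma)<1$ imply that $X$ is toric?
\end{question}

The answer is positive by \cite{BMSZ} when $\iota$ and all $m_j$ vanish. It is positive by Theorem~\ref{thm:main} when the pair is $\epsilon$-log canonical and $\mu<\min\{\epsilon,\iota\}$.

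\end{document}
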